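\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{conj}{Conjecture}

\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\IC}{\mathrm{IC}}
\newcommand{\AV}{\mathrm{AV}}
\newcommand{\av}{\mathrm{av}}
\newcommand{\cc}{\mathrm{cc}}
\DeclareMathOperator{\Hom}{Hom}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cV}{\mathcal V}
\newcommand{\bZ}{\mathbf Z}
\newcommand{\bU}{\mathbf U}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
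\newcommand{\ol}{\overline}

\begin{document}
\title{Kazhdan-Lusztig cells and microlocal cells of spherical varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The set of Borel orbits in a smooth spherical variety has two natural
partitions: into Kazhdan-Lusztig cells, and into microlocal cells, defined by
the general conormal vectors. We compare them for a group of any type and any
such variety with connected Borel stabilizers. We prove that two orbits lie in
the same Kazhdan-Lusztig cell iff their intersection cohomology sheaves have
the same associated variety. We construct a canonical triangular bijection
between the Kazhdan-Lusztig cells and the microlocal cells lying over special
nilpotent orbits. In type $A$ the two partitions coincide. The conjectures of
Travkin on mirabolic cells and of Tanisaki on highest weight modules are two
particular cases.
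\end{abstract}

\maketitle

\section{Introduction}

\subsection{}
The symmetric group is divided into cells in two ways. One may use the ideals
of the Hecke algebra spanned by parts of the Kazhdan-Lusztig basis~\cite{KL},
or the general conormal vectors to the Schubert cells~\cite{Sp}. Both
partitions are computed by the Robinson-Schensted algorithm, so they agree.
For other Weyl groups they differ: all nilpotent orbits appear in the conormal
geometry, while the two-sided Kazhdan-Lusztig cells correspond to the special
orbits only.

R.~Travkin~\cite{Tr} studied the two partitions for the $\GL(V)$-orbits in
$\Fl(V)\times\Fl(V)\times V$. He computed the conormal one, whose parts he
called {\em microlocal cells}, by a mirabolic RSK algorithm. He showed that it
refines the partition into Kazhdan-Lusztig (KL) cells, and conjectured that the
two coincide.

\subsection{}
The question makes sense for any smooth $G$-variety $X$ with finitely many
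orbits of a Borel subgroup $B$, since these orbits give a Hecke module with a
KL basis~\cite{MS}. The isomorphism class of this module has been related to
the moment map $\mu\colon T^*X\to\fg^*$ in~\cite{MQYZ,KSh}; see~\cite{FGT} for
its role in relative Langlands duality. Those results do not describe the
cells, which depend on the basis.

The cells have been compared with the conormal geometry for particular
varieties, mostly by means of tableaux. For the group case see~\cite{BB,Jo}.
For symmetric varieties of classical groups see~\cite{BV2,Mc1,Tp}. For $X=G/B$,
T.~Tanisaki~\cite{Ta} conjectured a triangular bijection between the one-sided
cells and the orbital varieties of special orbits, and W.~McGovern~\cite{Mc2}
treated the classical types.

\subsection{}
We answer the question for every $G$ and every $X$ in which the stabilizers of
points in $B$ are connected. Let $\Omega_v\subset X$ be a $B$-orbit, $\Lambda_v$
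the closure of its conormal bundle, and $\IC_v$ its intersection cohomology
sheaf. Consider two closed subvarieties of $T^*X$:
$$Z_v=G\cdot\Lambda_v\ \subset\ \AV(v)=G\cdot SS(\IC_v).$$
The microlocal cells are the fibers of $v\mapsto Z_v$. A microlocal cell is
{\em special} if $\mu(Z_v)$ is dense in the closure of a special nilpotent
orbit. We call $\AV(v)$ the {\em associated variety}. Our results are as follows
(Theorem~\ref{main}, Corollary~\ref{sep} and Theorem~\ref{typeA}).

\smallskip
1. Two orbits lie in the same KL cell iff their associated varieties are equal.

2. There is exactly one bijection between the KL cells and the special
microlocal cells under which every KL cell meets its partner. The associated
varieties are triangular with respect to it.

3. If $G$ is of type $A$, the KL cells are the microlocal cells.

\smallskip
The cases $X=\GL(V)\times V$ and $X=G/B$ give the conjectures of Travkin and
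Tanisaki, see~\ref{mirabolic} and~\ref{modules}. In~\ref{sharp} we explain why
the assumption on stabilizers cannot be dropped, and why ``triangular'' cannot
be replaced by ``diagonal''. We do not determine the nonspecial constituents of
the cell modules; subsection~\ref{open} contains a conjecture about them.

\subsection{}
The proof uses neither tableaux nor the classification of spherical varieties.
For an even nilpotent orbit the bijection can be read off from the orbits of a
parabolic subgroup. A general special orbit need not be induced, but it is the
saturation of an even orbit in a Levi subalgebra. We restrict the action to the
corresponding parabolic subgroup, apply the even case there, and descend to $G$.
This descent (subsections~\ref{levi}--\ref{end}) is the main step.

\subsection{Sources of the arguments}
Proposition~\ref{springer} is known, cf.~\cite{KT,Gi,Ro,MQYZ,KSh}.
Propositions~\ref{cells} and~\ref{top} are modelled on the theory of cells of
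Harish-Chandra modules~\cite{BV2,Mc1}. The use of the Perron-Frobenius theorem
is taken from T.~Kildetoft and V.~Mazorchuk~\cite{KM}. The parametrization of
parabolic orbits in~\ref{even} appears for symmetric varieties in~\cite{CNT}.
The irreducibility of cell modules in type $A$ is known in a more general
setting~\cite{MM}.

\section{$B$-orbits in $X$ and microlocal cells}

\subsection{}
Let $G$ be a connected linear algebraic group over $\CC$. We do not assume $G$
reductive, because we will apply all the statements to parabolic subgroups as
well. Let $B$ be a Borel subgroup and $\cB=G/B$. The Weyl group $W$ and the
nilpotent orbits are those of the reductive quotient of $G$. We identify
$\fb^\perp\subset\fg^*$ with the nilradical $\fn$ of the Borel subalgebra of
this quotient, so that the nilpotent orbits lie in $\fg^*$.

Let $\cO$ be a nilpotent orbit, $e\in\cO$, and $A(e)=\pi_0(G_e)$. We recall some
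facts of Springer theory, see~\cite{Sp,CG}. The Springer fiber
$\cB_e=\{gB\mid g^{-1}e\in\fn\}$ has pure dimension $\dim\cB-\frac12\dim\cO$. The
$A(e)$-orbits on the set of its irreducible components correspond bijectively to
the {\em orbital varieties} of $\cO$, that is, the closures of the components of
$\cO\cap\fn$.

The top homology $H(\cB_e)$ with real coefficients carries an action of $W$
commuting with $A(e)$. We normalize it so that $H(\cB_0)$ is the sign
representation. Each irreducible $W$-module occurs in $H(\cB_e)$ for exactly one
orbit, called its {\em support}. The module
$$E_\cO=H(\cB_e)^{A(e)}$$
is absolutely irreducible and occurs once in $H(\cB_e)$. The sums over
$A(e)$-orbits of components form a basis of $E_\cO$, indexed by the orbital
varieties of $\cO$.

\subsection{Microlocal cells}
Throughout the paper, {\em $X$ is a smooth connected $G$-variety with finitely
many $B$-orbits, and the stabilizer in $B$ of each point of $X$ is connected.}

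Let $\Omega_v$, $v\in\Sigma$, be the $B$-orbits. The irreducible components of
$\mu^{-1}(\fn)$ are the closures $\Lambda_v$ of their conormal bundles. Put
$$Y=\{(gB,\xi)\in\cB\times T^*X\mid g^{-1}\mu(\xi)\in\fn\}.$$
Its components are $Y_v=G\times^B\Lambda_v$, all of dimension $\dim\cB+\dim X$.
The projection $Y\to T^*X$ is proper and maps $Y_v$ onto $Z_v=G\cdot\Lambda_v$.

Let $\cO_v$ be the nilpotent orbit dense in $\mu(Z_v)$, and let $\cV_v$ be the
closure of $\mu(\Lambda_v)$. Denote by $\bZ_\cO$ the set of the varieties $Z_v$
with $\cO_v=\cO$. The {\em microlocal cell} of $C\in\bZ_\cO$ is the set
$\{v\mid Z_v=C\}$.

\begin{lem}\label{micro}
a) The elements of $\bZ_\cO$ are the closures of those components of
$\mu^{-1}(\cO)$ which have dimension $\dim X+\frac12\dim\cO$. In particular, none
of them contains another.

b) Let $C\in\bZ_\cO$, and let $A_C\subset A(e)$ be the stabilizer of a component
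of $C\cap\mu^{-1}(e)$. The microlocal cell of $C$ is in bijection with the set of
$A_C$-orbits of components of $\cB_e$. For $v$ in this cell, $\cV_v$ is the
orbital variety given by the corresponding $A(e)$-orbit. Thus every orbital
variety of $\cO$ equals $\cV_v$ for some $v$ with $Z_v=C$.
\end{lem}

\begin{proof}
The preimage of $\mu^{-1}(\cO)$ in $Y$ is $G\times^{G_e}(\cB_e\times\mu^{-1}(e))$.
Its components correspond to the $A(e)$-orbits of pairs $(b,c)$, where $b$ is a
component of $\cB_e$ and $c$ is a component of $\mu^{-1}(e)$. The $Y_v$ with
$\cO_v=\cO$ are the closures of the components of dimension $\dim Y$. As $\cB_e$
is equidimensional, this condition involves only $c$, and it is the condition
in~a). The image of such a component in $T^*\cB$ is $G\cdot(b\times\{e\})$, which
gives~b).
\end{proof}

\section{The $W$-module of orbits and KL cells}

\subsection{}
Let $M$ be the Grothendieck group of $B$-equivariant constructible complexes on
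$X$, tensored with $\RR$. The stabilizers being connected, the classes $[\IC_v]$
form a basis of $M$, the {\em KL basis}. The characteristic cycle identifies $M$
with the span of the cycles $[\Lambda_v]$, and
\begin{equation}\label{cycle}
[\IC_v]=\sum_u m_{uv}[\Lambda_u].
\end{equation}
Here $m_{uv}\ge0$, $m_{vv}=1$, and $m_{uv}=0$ unless
$\Omega_u\subset\ol\Omega_v$. So $\AV(v)$ is the union of the $Z_u$ with
$m_{uv}>0$.

For a constructible complex $K$ on $\cB$ and a $B$-equivariant complex $F$ on
$X$, the convolution $K*F$ is the direct image of their twisted product under
$G\times^BX\to X$. Let $\Delta_w$, $\nabla_w$ and $\IC_w$ be the standard,
costandard and simple perverse sheaves on $\cB$ attached to $w\in W$. We let $w$
act on $M$ by convolution with $\Delta_w$.

Two elements of $\Sigma$ lie in the same {\em KL cell} if their KL basis vectors
belong to the same submodules spanned by parts of the KL basis. A cell $\cC$
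gives a subquotient $M_\cC$ of $M$ with basis $[\IC_v]$, $v\in\cC$. For a simple
reflection $s$, the complex $\IC_s*\IC_v$ is either $\IC_v[1]\oplus\IC_v[-1]$ or
a semisimple perverse sheaf. Hence the action of the Hecke algebra, used
in~\cite{MS,Tr}, defines the same cells.

\subsection{The conormal basis}
For a closed subset $S\subset T^*X$, let $M(S)$ be the span of the $[\Lambda_v]$
with $\Lambda_v\subset S$. We write $M(\ol\cO)$ and $M(\partial\cO)$ when $S$ is
the preimage of $\ol\cO$ or of $\partial\cO=\ol\cO\setminus\cO$.

\begin{prop}\label{springer}
a) If $S$ is closed and $G$-stable, then $M(S)$ is a submodule. Therefore each
$C\in\bZ_\cO$ gives a subquotient $M_C$ with basis $\{[\Lambda_v]\mid Z_v=C\}$,
and
$$M(\ol\cO)/M(\partial\cO)=\bigoplus_{C\in\bZ_\cO}M_C.$$

b) The map sending $[\Lambda_v]$ to the sum of the components in the
corresponding $A_C$-orbit is an isomorphism of $W$-modules
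$M_C\cong H(\cB_e)^{A_C}$.
\end{prop}

\begin{proof}
We recall the standard argument. View $B$-equivariant complexes on $\cB$ and $X$
as $G$-equivariant complexes on $\cB\times\cB$ and $\cB\times X$. Convolution is
then a noncharacteristic restriction of an external product, followed by a
proper direct image. So it commutes with taking characteristic cycles
(\cite{KS},~section~9.4). For $X=\cB$ this identifies $\RR[W]$ with the top
Borel-Moore homology of the Steinberg variety~\cite{KT,Gi}. In general it
identifies $M$ with the top Borel-Moore homology of
$Y=T^*\cB\times_{\fg^*}T^*X$, with the convolution action.

The homology of $Y$ is the hypercohomology of the $!$-pullback of the Springer
sheaf under $\mu$, and $W$ acts through its action on that sheaf
(\cite{CG},~section~8.6). The action is thus compatible with passing to closed
and open subsets of $T^*X$, whence~a). Over a small dense open subset of $C$,
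the top homology is the space of sections of a local system with fiber
$H(\cB_e)$, whose monodromy is given by $A_C$. This gives~b).
\end{proof}

In particular, $E_\cO$ occurs once in $M_C$, and this copy of $E_\cO$ contains
the vector $\sum_{Z_v=C}[\Lambda_v]$. Averaging over $A(e)$ gives a homomorphism
$$\av_C\colon M_C\to E_\cO,$$
which sends $[\Lambda_v]$ to a positive multiple of the basis vector indexed
by~$\cV_v$.

\subsection{Families}\label{families}
The algebra $R=\RR[W]$ has two KL bases,
$$\theta_w=\sum_yP_{y,w}(1)\,y,\qquad
\gamma_w=\sum_y(-1)^{\ell(w)-\ell(y)}P_{y,w}(1)\,y,$$
and $\gamma_w$ is the class of $\IC_w$. Put $\theta=\sum_w\theta_w$. Call a set
$\Xi$ of special orbits {\em closed} if it contains every special orbit in the
closure of each of its members. We need three known facts about $W$.

\smallskip
(F1) The irreducible $W$-modules are partitioned into families $\cF_\cO$, indexed
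by the special orbits. The only special representation in $\cF_\cO$ is $E_\cO$,
and the support of each member of $\cF_\cO$ lies in $\ol\cO$.
See~\cite{Lu},~Chapters~4 and~13, and~\cite{GM},~Proposition~2.2.

(F2) For a closed set $\Xi$, write $R=R_\Xi\oplus R^\Xi$, where $R_\Xi$ is the sum
of the simple two-sided ideals belonging to the families $\cF_\cO$, $\cO\in\Xi$,
and $R^\Xi$ is the sum of the others. Then $R_\Xi$ is spanned by some of the
$\gamma_w$, and $R^\Xi$ is spanned by some of the $\theta_w$. Indeed, the families
correspond to the two-sided cells, the KL order on them is the closure order on
special orbits, and tensoring with the sign reverses it.
See~\cite{BV1}, \cite{Lu},~Chapter~5, and~\cite{Ge}.

(F3) In a left cell module of $R$ for the basis $\{\theta_w\}$, the
Perron-Frobenius eigenvector of $\theta$ generates an irreducible special
representation. See~\cite{KM},~section~6.3.

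\begin{lem}\label{tilt}
a) For $w\in W$ there is a perverse sheaf $T_w$ on $\cB$ of class $\theta_w$ such
that the functor $F\mapsto T_w*F$ is exact for the perverse $t$-structures. So
$\theta_w$ has a nonnegative matrix in the KL basis of $M$.

b) The variety $\AV(v)$ depends only on the KL cell $\cC$ of $v$. We denote it
by $\AV(\cC)$.
\end{lem}

\begin{proof}
a) Take the indecomposable tilting sheaf of~\cite{BBM}. It has a filtration by
the $\Delta_y$ and a filtration by the $\nabla_y$, with multiplicities
$P_{y,w}(1)$. The map $ByB\times^BX\to X$ is affine. So for perverse $F$ the
complex $\Delta_y*F$ lies in perverse degrees $\ge0$, and $\nabla_y*F$ lies in
perverse degrees $\le0$. Hence $T_w*F$ is perverse.

b) By Proposition~\ref{springer}, $\theta_w[\IC_v]\in M(\AV(v))$. By a)
and~\eqref{cycle} there are no cancellations, so each $[\IC_u]$ occurring in
$\theta_w[\IC_v]$ satisfies $\AV(u)\subset\AV(v)$.
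\end{proof}

Write $u\preceq v$ if $[\IC_u]$ occurs in $\theta[\IC_v]$. By part~a), this is a
preorder whose equivalence classes are the KL cells. In particular, all the
entries of the matrix of $\theta$ on $M_\cC$ are positive.

\subsection{The structure of the cell modules}

\begin{prop}\label{cells}
One can attach to each KL cell $\cC$ a special orbit $\cO(\cC)$ so that:

a) All constituents of $M_\cC$ lie in $\cF_{\cO(\cC)}$. For a closed set $\Xi$,
the submodule $R_\Xi M$ is spanned by the KL basis vectors of the cells with
$\cO(\cC)\in\Xi$.

b) The module $E_{\cO(\cC)}$ occurs in $M_\cC$ exactly once.

c) Distinct cells with the same orbit are incomparable under $\preceq$.
\end{prop}

\begin{proof}
a) The submodule $R_\Xi M$ is the annihilator of $R^\Xi$ in $M$. By (F2) it is
spanned by the classes $[\IC_w*\IC_v]$ with $\gamma_w\in R_\Xi$. Let
$\theta_x\in R^\Xi$. The perverse sheaf $T_x*\IC_w$ has class
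$\theta_x\gamma_w=0$, so it vanishes. Then $T_x*(\IC_w*\IC_v)=0$. By exactness,
$T_x$ kills every simple constituent of every perverse cohomology sheaf of
$\IC_w*\IC_v$. So the classes of these constituents lie in $R_\Xi M$. Thus
$R_\Xi M$ is spanned by a part of the KL basis, indexed by a union of cells
$\Sigma_\Xi$.

The map $\Xi\mapsto\Sigma_\Xi$ preserves unions and intersections. Hence there is
a least $\Xi$ with $\cC\subset\Sigma_\Xi$, and it has a unique maximal element
$\cO$. Put $\cO(\cC)=\cO$. Then $M_\cC$ is a subquotient of
$$M^\cO:=R_\Xi M/R_{\Xi\setminus\{\cO\}}M,$$
all of whose constituents lie in $\cF_\cO$.

b) Fix $v\in\cC$. Among the $w$ with $\theta_w[\IC_v]\ne0$ in $M_\cC$, choose one
for which the least left ideal containing $\theta_w$ and spanned by some
$\theta_x$ is minimal. Then $a\mapsto a[\IC_v]$ induces a nonzero homomorphism
from the left cell module of $w$ to $M_\cC$, with a nonnegative matrix. It sends
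the Perron-Frobenius eigenvector of $\theta$ to a nonzero nonnegative eigenvector.
This must be the Perron-Frobenius eigenvector in $M_\cC$. By (F3) it generates a
special representation, which is $E_\cO$ by~a). Its eigenvalue $r$ is simple, so
$E_\cO$ occurs only once. Note that $r$ is the spectral radius of $\theta$ on
$E_\cO$, so it depends only on $\cO$.

c) The element $\theta$ is fixed by $w\mapsto w^{-1}$, so it is selfadjoint for
an invariant inner product on $M^\cO$. Its spectral radius there is $r$. Hence the
operators $r^{-n}\theta^n$ on $M^\cO$ are bounded. Suppose $\cC'\prec\cC$ are
distinct cells with the orbit $\cO$. The block $\theta_{\cC'\cC}$ of the matrix of
$\theta$ has positive entries, and entrywise
$$(\theta^n)_{\cC'\cC}\ \ge\ \sum_{k=0}^{n-1}
(\theta_{\cC'\cC'})^k\,\theta_{\cC'\cC}\,(\theta_{\cC\cC})^{n-1-k}.$$
By the Perron-Frobenius theorem the right side grows like $nr^n$. This is a
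contradiction.
\end{proof}

We write $\cO(v)=\cO(\cC)$ for $v\in\cC$. In general $\cO(v)$ differs from $\cO_v$.

\subsection{Comparison of the two bases}
Fix a special orbit $\cO$, and let $\Xi$ be the set of special orbits in $\ol\cO$.
By Proposition~\ref{springer}, $M(\ol\cO)$ is the sum of the isotypic components
of $M$ with support in $\ol\cO$, and likewise for $M(\partial\cO)$. So (F1) gives
\begin{equation}\label{incl}
R_\Xi M\subset M(\ol\cO),\qquad R_{\Xi\setminus\{\cO\}}M\subset M(\partial\cO).
\end{equation}
By Proposition~\ref{cells}.c), $M^\cO$ is the direct sum of its cell modules. We
obtain a homomorphism
\begin{equation}\label{cc}
\cc\colon\bigoplus_{\cO(\cC)=\cO}M_\cC\longrightarrow\bigoplus_{C\in\bZ_\cO}M_C.
\end{equation}
Its $C$-component $\cc_C$ retains the terms of~\eqref{cycle} with $Z_u=C$. The
$E_\cO$-isotypic component of each side is identified with that of $M$, and $\cc$
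respects these identifications.

\begin{prop}\label{top}
a) The number of KL cells with $\cO(\cC)=\cO$ equals $|\bZ_\cO|$.

\noindent Let $\cC$ be such a cell, and $v\in\cC$.

b) The orbit $\cO$ is dense in $\mu(\AV(\cC))$.

c) For $C\in\bZ_\cO$, the map $\av_C\circ\cc_C\colon M_\cC\to E_\cO$ is nonzero
iff $C\subset\AV(\cC)$.

d) The set of orbital varieties $\{\cV_u\mid m_{uv}>0,\ Z_u=C\}$ is the same for
all $C\in\bZ_\cO$ contained in $\AV(\cC)$.
\end{prop}

\begin{proof}
Each summand on either side of~\eqref{cc} contains $E_\cO$ once, which gives~a).
We have $\mu(\AV(\cC))\subset\ol\cO$ by~\eqref{incl}, and $\cc(M_\cC)\ne0$, which
gives~b).

By b) and Lemma~\ref{micro}.a), $C\subset\AV(v)$ iff $C=Z_u$ for some $u$ with
$m_{uv}>0$. The vector $\av_C\,\cc_C[\IC_v]$ is a combination, with positive
coefficients, of exactly the basis vectors listed in~d). This gives~c). Finally,
$\Hom_W(M_\cC,E_\cO)$ is one-dimensional. So the nonzero maps in~c) are
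proportional to one another, which gives~d).
\end{proof}

\section{KL cells and special microlocal cells}

\subsection{}
We can now state the main result.

\begin{thm}\label{main}
Let $\cO$ be a special nilpotent orbit. One can number the KL cells with
$\cO(\cC)=\cO$ as $\cC_1,\dots,\cC_n$, and the elements of $\bZ_\cO$ as
$C_1,\dots,C_n$, so that:

a) $\cC_i$ meets the microlocal cell of $C_i$; in particular,
$C_i\subset\AV(\cC_i)$.

b) $C_j\not\subset\AV(\cC_i)$ for $j>i$.
\end{thm}

\begin{cor}\label{sep}
Two orbits $u,v\in\Sigma$ lie in the same KL cell iff $\AV(u)=\AV(v)$. There is a
unique bijection between the KL cells and the special microlocal cells under
which every KL cell meets its partner.
\end{cor}

\begin{proof}
List the special orbits in an order refining the closure order, and concatenate
the lists given by the theorem. By Proposition~\ref{top}.b), properties a) and b)
hold for the total list. So the varieties $\AV(\cC_i)$ are pairwise distinct, and
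the first claim follows from Lemma~\ref{tilt}.b). Any bijection as in the second
claim sends $\cC_i$ to some $C_j$ with $j\le i$, and hence to $C_i$.
\end{proof}

To prove the theorem it suffices to establish the following statement.

\smallskip
$(*)$ {\em For every proper subset $\bU\subset\bZ_\cO$ there is $v\in\Sigma$ such
that $\cO(v)=\cO$, $Z_v\in\bZ_\cO\setminus\bU$, and every $C\in\bZ_\cO$ contained
in $\AV(v)$ belongs to $\bU\cup\{Z_v\}$.}

\smallskip
Indeed, apply $(*)$ successively to $\bU=\{C_1,\dots,C_{i-1}\}$, put $C_i=Z_v$,
and let $\cC_i$ be the KL cell of $v$. Then a) and b) hold, so the cells $\cC_i$
are distinct. By Proposition~\ref{top}.a) there are no other cells with the
orbit~$\cO$.

\subsection{The case of an even orbit}\label{even}
Suppose $\cO$ is even. Let $Q\supset B$ be the parabolic subgroup given by its
weighted Dynkin diagram. Then the moment map $G\times^Q\fq^\perp\to\fg^*$ has
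image $\ol\cO$ and is bijective over $\cO$.

The variety $\mu^{-1}(\fq^\perp)$ is the union of the conormal bundles to the
$Q$-orbits in $X$. So its components are the $\Lambda_v$ with $v\in\Sigma^Q$,
where $\Sigma^Q$ is the set of $B$-orbits with $Q$-stable closure. The map
$G\times^Q\mu^{-1}(\fq^\perp)\to T^*X$ is bijective over $\mu^{-1}(\cO)$, and its
source has pure dimension $\dim X+\frac12\dim\cO$. Hence each $C\in\bZ_\cO$ equals
$Z_v$ for exactly one $v\in\Sigma^Q$.

Among the $v\in\Sigma^Q$ with $Z_v\in\bZ_\cO\setminus\bU$, take one with
$\dim\Omega_v$ least. The sheaf $\IC_v$ is $Q$-equivariant. So any $u\ne v$ with
$m_{uv}>0$ lies in $\Sigma^Q$ and has $\dim\Omega_u<\dim\Omega_v$. For such $u$,
either $\cO_u\subset\partial\cO$ or $Z_u\in\bU$. Proposition~\ref{top}.b) now gives
$\cO(v)=\cO$. This proves $(*)$, and hence the theorem, for the even orbits of any
connected group.

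\subsection{Restriction to a parabolic subgroup}\label{levi}
Now let $\cO$ be any special orbit with $\bZ_\cO\ne\varnothing$. By the
Bala-Carter theorem there is a parabolic subgroup $P\supset B$, with reductive
quotient $L$, such that $\cO$ contains a distinguished nilpotent orbit $\cO_L$ of
$\fl$. Here we view $\fl$ as a standard Levi subalgebra of the reductive quotient
of $\fg$. The orbit $\cO_L$ is even, hence Richardson, hence special for $L$
(see~\cite{CM},~Chapters~7 and~8).

The group $P$ has the same Borel subgroup as $G$. So everything proved above
applies to $X$ as a $P$-variety. The space $M$ and its two bases are unchanged,
and the action is restricted to the Weyl group $W_L$. We mark the objects defined
for $P$ by a prime: $Z'_v=P\cdot\Lambda_v$, $\cO'_v$, $\AV'(v)$,
$\bZ'_{\cO_L}$. We put $E'=E_{\cO_L}$.

The restriction $\fg^*\to\fp^*$ induces the projection $\rho\colon\fn\to\fn\cap\fl$,
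and $\cO'_v$ is the $L$-orbit meeting $\rho(\cV_v)$ in a dense subset. In particular,
\begin{equation}\label{dep}
\cO'_v\ \text{depends only on}\ \cV_v.
\end{equation}

\begin{lem}\label{sat}
a) If $\cO_v\subset\ol\cO$ and $\cO_L\subset\ol{\cO'_v}$, then $\cO_v=\cO$ and
$\cO'_v=\cO_L$.

b) The restriction of $E_\cO$ to $W_L$ contains $E'$.
\end{lem}

\begin{proof}
a) For $x\in\fn$, the element $\rho(x)$ is a limit of conjugates of $x$ under a
central one-parameter subgroup of $L$. Therefore
$\cO_L\subset\ol{\cO'_v}\subset\ol{\cO_v}\subset\ol\cO$. As $\cO_L\subset\cO$, we get
$\cO_v=\cO$ and $\cO'_v\subset\cO$. For $x\in\fl$ we have $[\fg,x]\cap\fl=[\fl,x]$,
so every $L$-orbit in $\cO\cap\fl$ is open in $\cO\cap\fl$. Hence $\cO'_v=\cO_L$.

b) Take $C\in\bZ_\cO$ and an orbital variety of $\cO$ containing a point of
$\cO_L\cap\fn$. By Lemma~\ref{micro}.b) it equals $\cV_v$ for some $v$ with
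$Z_v=C$. By a), $\cO'_v=\cO_L$. Put $D=Z'_v$.

Let $S$ be the union of all $Z'_u\ne D$ with $Z_u\subset C$. If $D\subset Z'_u$
and $Z_u\subset C$, then $\cO'_u=\cO_L$ by a), and so $Z'_u=D$ by
Lemma~\ref{micro}.a). Thus $D\not\subset S$, and $M(C)/M(S)=M_D$. Also, $Z'_u=D$
implies $Z_u=G\cdot D=C$. Hence $M_D$ is a quotient of $M_C$ as a $W_L$-module.
The quotient map sends the vector $\sum_{Z_u=C}[\Lambda_u]$ of $E_\cO$ to the
nonzero vector $\sum_{Z'_u=D}[\Lambda_u]$ of $E'$.
\end{proof}

\subsection{Two bases of a multiplicity space}
Apply Theorem~\ref{main} to $P$ and the even orbit $\cO_L$. We get KL cells
$\cD_1,\dots,\cD_m$ for $P$, a numbering $D_1,\dots,D_m$ of $\bZ'_{\cO_L}$, and
elements $v_i\in\cD_i$ with $Z'_{v_i}=D_i$.

For a $W_L$-module $N$ put $\Phi(N)=\Hom_{W_L}(E',N)$. This is an exact functor.
By~\eqref{cc} for $P$, the space $\Phi(M)$ has two decompositions into lines:
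$$\bigoplus_i\Phi(M_{\cD_i})=\Phi(M)=\bigoplus_i\Phi(M_{D_i}).$$
Choose nonzero vectors $\kappa_i\in\Phi(M_{\cD_i})$ and
$\varepsilon_i\in\Phi(M_{D_i})$. They have the following properties.

\smallskip
(i) The vector $\varepsilon_j$ occurs in $\kappa_i$ iff $D_j\subset\AV'(v_i)$.
This is Proposition~\ref{top}.c) for $P$. In particular,
$\kappa_i\in\RR^\times\varepsilon_i+\sum_{j<i}\RR\varepsilon_j$.

(ii) If a $W_L$-submodule $N\subset M$ is spanned by a part of the KL basis, then
$\Phi(N)$ is spanned by the $\kappa_i$ with $[\IC_{v_i}]\in N$.

(iii) If $S\subset T^*X$ is closed and $P$-stable, then $\Phi(M(S))$ is spanned by
the $\varepsilon_i$ with $D_i\subset S$.

\smallskip
To see (ii), note that $N$ induces on the left side of~\eqref{cc} for $P$ the sum
of the indicated $M_{\cD_i}$, and that $E'$ occurs in no other cell module of $P$.
The same argument on the right side gives (iii).

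Let $\Xi$ be the set of special orbits of $G$ in $\ol\cO$. Put
$$K=\Phi(R_\Xi M),\qquad K_C=\Phi(R_\Xi M(C))\quad(C\in\bZ_\cO),$$
$$J=\{i\mid\cO(v_i)\subset\ol\cO\},\qquad I_C=\{i\mid Z_{v_i}=C\}.$$
The sets $I_C$ are disjoint. By (ii) and Proposition~\ref{cells}.a), the vectors
$\kappa_i$, $i\in J$, form a basis of $K$.

\begin{lem}\label{split}
We have $K=\bigoplus_{C\in\bZ_\cO}K_C$. Each $K_C$ is nonzero and lies in the span
of the $\varepsilon_i$, $i\in I_C$.
\end{lem}

\begin{proof}
If $\mu(D_i)\subset\ol\cO$, then $G\cdot D_i=Z_{v_i}$ belongs to $\bZ_\cO$ by
Lemma~\ref{sat}.a). So (iii) shows that $\Phi(M(\partial\cO))=0$, and that
$\Phi(M(C))$ is spanned by the $\varepsilon_i$, $i\in I_C$. By~\eqref{incl},
$$R_\Xi M=R_\Xi M(\ol\cO)=R_\Xi M(\partial\cO)+\sum_{C\in\bZ_\cO}R_\Xi M(C).$$
Applying $\Phi$ we get $K=\sum K_C$. The sum is direct because the $I_C$ are
disjoint. Finally, $R_\Xi M(C)$ contains $E_\cO$, so $K_C\ne0$ by
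Lemma~\ref{sat}.b).
\end{proof}

\subsection{End of the proof of Theorem~\ref{main}}\label{end}
Let $\bU$ be a proper subset of $\bZ_\cO$, and put $K_\bU=\bigoplus_{C\in\bU}K_C$.
By Lemma~\ref{split}, $K_\bU\ne K$. Let $i$ be the least element of $J$ with
$\kappa_i\notin K_\bU$. We claim that $v=v_i$ satisfies~$(*)$.

Since $\varepsilon_i$ occurs in $\kappa_i\in K$, the variety $C_0=Z_v$ belongs to
$\bZ_\cO$, and $i\in I_{C_0}$. As $\cO(v)\subset\ol\cO$, Proposition~\ref{top}.b)
gives $\cO(v)=\cO$.

Let $C\ne C_0$, and let $\kappa$ be the component of $\kappa_i$ in $K_C$. Since
$i\notin I_C$, the vector $\kappa$ involves only the $\varepsilon_j$ with $j<i$. It
lies in $K$, so by (i) it is a combination of the $\kappa_j$ with $j\in J$ and
$j<i$. By the choice of $i$, all these vectors lie in $K_\bU$. We conclude that
\begin{equation}\label{supp}
\kappa_i\in K_\bU+K_{C_0}.
\end{equation}
As $\kappa_i\notin K_\bU$, it follows that $C_0\notin\bU$.

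Now let $C\in\bZ_\cO$ be contained in $\AV(v)$. We have $m_{vv}=1$ and $Z_v=C_0$.
So Proposition~\ref{top}.d) provides $u$ with $m_{uv}>0$, $Z_u=C$ and
$\cV_u=\cV_v$. By~\eqref{dep}, $\cO'_u=\cO'_v=\cO_L$. Hence $Z'_u=D_j$ for some $j$,
and $j\in I_C$ because $G\cdot D_j=Z_u=C$. Since $D_j\subset\AV'(v)$, the vector
$\varepsilon_j$ occurs in $\kappa_i$ by~(i). Then~\eqref{supp} forces
$C\in\bU\cup\{C_0\}$. This proves $(*)$ and the theorem. \qed

\section{Applications}

\subsection{Type $A$}

\begin{thm}\label{typeA}
If all simple factors of the reductive quotient of $G$ are of type $A$, then the
KL cells of $X$ coincide with its microlocal cells. The module $M_\cC$ is the
irreducible module $E_{\cO_v}$, for any $v\in\cC$.
\end{thm}

\begin{proof}
In this case every orbit $\cO$ is special, $\cF_\cO=\{E_\cO\}$ and
$H(\cB_e)=E_\cO$. Take the total list of pairs $(\cC_i,C_i)$ from the proof of
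Corollary~\ref{sep}. It now includes all the microlocal cells. If
$C_i\in\bZ_\cO$, then $M_{\cC_i}\cong E_\cO\cong M_{C_i}$ by
Propositions~\ref{springer} and~\ref{cells}. So $\cC_i$ has as many elements as
the microlocal cell of $C_i$.

For $v\in\cC_i$ we have $Z_v\subset\AV(\cC_i)$, so $Z_v=C_j$ with $j\le i$. Thus
$\cC_1\cup\dots\cup\cC_i$ is contained in the union of the first $i$ microlocal
cells. The two unions have the same cardinality, so they are equal for every~$i$.
\end{proof}

\subsection{Mirabolic cells}\label{mirabolic}
Let $G=\GL(V)\times\GL(V)$ act on $X=\GL(V)\times V$ by
$(g_1,g_2)(g,x)=(g_1gg_2^{-1},g_1x)$. The $B$-orbits correspond to the
$\GL(V)$-orbits in $\Fl(V)\times\Fl(V)\times V$. A stabilizer is the set of
invertible operators in an affine space of operators, so it is connected. Our KL
cells are the bimodule KL cells of~\cite{Tr}, and our microlocal cells are the
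two-sided microlocal cells defined there. So Theorem~\ref{typeA} contains
Conjecture~1 of~\cite{Tr}: the bimodule KL cells are given by the triple of
partitions in the mirabolic RSK correspondence. Replacing one factor of $G$ by
its Borel subgroup, we get the same statement for one-sided cells.

The stabilizers are connected for the same reason in many other cases. Among them
are $(\GL_{n+1}\times\GL_n)/\GL_n$, the spaces of rectangular matrices, and the
spherical products of partial flag varieties of $\GL(V)$.

\subsection{Associated varieties of $(\fg,H)$-modules}\label{modules}
Let $G$ be reductive and $X=G/H$. Beilinson-Bernstein localization attaches to
$v\in\Sigma$ a simple $(\fg,H)$-module $L_v$ with trivial infinitesimal character.
Its associated variety $\mathrm V(L_v)\subset\fh^\perp$ is the moment image of the
characteristic variety~\cite{BB}, so $\AV(v)=G\times^H\mathrm V(L_v)$. By
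Lemma~\ref{micro}, the set $\bZ_\cO$ consists of the $H$-orbits of components of
$\cO\cap\fh^\perp$ of dimension $\frac12\dim\cO$. We obtain the following.

\begin{cor}
Let $H\subset G$ be a subgroup acting on $\cB$ with finitely many orbits and
connected stabilizers. Then $\mathrm V(L_u)=\mathrm V(L_v)$ iff $u$ and $v$ lie in
the same KL cell. The cells are in triangular bijection with the $H$-orbits of
components of $\cO\cap\fh^\perp$ of dimension $\frac12\dim\cO$, where $\cO$ runs
over the special orbits. \qed
\end{cor}

For $H=B$ the $L_v$ are the simple highest weight modules, the cells are the
one-sided cells of $W$, and the components are the orbital varieties. In this
case the corollary is the statement conjectured in~\cite{Ta}.

\subsection{Two limitations}\label{sharp}
The assumption on stabilizers is needed. Let $X=\GL_2/\mathrm O_2$, so that we
deal with $\mathrm O_2$-equivariant sheaves on $\mathbb P^1$. The rank one local
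system on $\mathbb P^1\setminus\{0,\infty\}$ with monodromy $-1$ has two
equivariant structures. The two resulting simple perverse sheaves have the same
singular support. Each is killed by convolution with $\IC_s$, so each forms a cell
by itself.

One cannot replace $j>i$ by $j\ne i$ in Theorem~\ref{main}.b). Already for
$X=G/B$ there are reducible associated varieties, both in types $B_3$ and
$C_3$~\cite{Ta} and in type $A$~\cite{Wi}.

\subsection{Nonspecial constituents}\label{open}
In the notation of Theorem~\ref{main}, the map
$\cc_{C_i}\colon M_{\cC_i}\to M_{C_i}$ is an isomorphism on the $E_\cO$-isotypic
components. We expect the following stronger statement, which we have not proved.

\begin{conj}
The map $\cc_{C_i}\colon M_{\cC_i}\to M_{C_i}$ is an isomorphism on the
$E$-isotypic components for every $E\in\cF_\cO$ with support $\cO$.
\end{conj}

For $X=G/B$ this is closely related to a conjecture of D.~K.~Hoang~\cite{Ho} on
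the stabilizers of components of Springer fibers.

\begin{thebibliography}{99}

\bibitem{BV1} D.~Barbasch, D.~Vogan, {\em Primitive ideals and orbital integrals
in complex exceptional groups}, J.~Algebra {\bf 80} (1983), 350--382.

\bibitem{BV2} D.~Barbasch, D.~Vogan, {\em Weyl group representations and
nilpotent orbits}, Progr. Math. {\bf 40} (1983), 21--33.

\bibitem{BBM} A.~Beilinson, R.~Bezrukavnikov, I.~Mirkovi\'c, {\em Tilting
exercises}, Mosc. Math.~J. {\bf 4} (2004), 547--557.

\bibitem{BB} W.~Borho, J.-L.~Brylinski, {\em Differential operators on
homogeneous spaces~III}, Invent. Math. {\bf 80} (1985), 1--68.

\bibitem{CG} N.~Chriss, V.~Ginzburg, {\em Representation theory and complex
geometry}, Birkh\"auser, Boston (1997).

\bibitem{CNT} D.~Ciubotaru, K.~Nishiyama, P.~Trapa, {\em Regular orbits of
symmetric subgroups on partial flag varieties}, Representation theory, complex
analysis, and integral geometry, Birkh\"auser (2012), 61--86.

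\bibitem{CM} D.~Collingwood, W.~McGovern, {\em Nilpotent orbits in semisimple
Lie algebras}, Van Nostrand Reinhold, New York (1993).

\bibitem{FGT} M.~Finkelberg, V.~Ginzburg, R.~Travkin, {\em Lagrangian
subvarieties of hyperspherical varieties}, arXiv:2310.19770.

\bibitem{Ge} M.~Geck, {\em On the Kazhdan-Lusztig order on cells and families},
Comment. Math. Helv. {\bf 87} (2012), 905--927.

\bibitem{GM} M.~Geck, G.~Malle, {\em On special pieces in the unipotent
variety}, Experiment. Math. {\bf 8} (1999), 281--290.

\bibitem{Gi} V.~Ginzburg, {\em $\fg$-modules, Springer's representations and
bivariant Chern classes}, Adv. in Math. {\bf 61} (1986), 1--48.

\bibitem{Ho} D.~K.~Hoang, {\em The action of component groups on irreducible
components of Springer fibers}, arXiv:2409.04076.

\bibitem{Jo} A.~Joseph, {\em On the variety of a highest weight module},
J.~Algebra {\bf 88} (1984), 238--278.

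\bibitem{KSh} G.~Kapon, G.~Shtotland, {\em On representations of Weyl groups
attached to spherical varieties}, arXiv:2607.24108.

\bibitem{KS} M.~Kashiwara, P.~Schapira, {\em Sheaves on manifolds}, Grundlehren
Math. Wiss. {\bf 292}, Springer (1990).

\bibitem{KT} M.~Kashiwara, T.~Tanisaki, {\em The characteristic cycles of
holonomic systems on a flag manifold}, Invent. Math. {\bf 77} (1984), 185--198.

\bibitem{KL} D.~Kazhdan, G.~Lusztig, {\em Representations of Coxeter groups and
Hecke algebras}, Invent. Math. {\bf 53} (1979), 165--184.

\bibitem{KM} T.~Kildetoft, V.~Mazorchuk, {\em Special modules over positively
based algebras}, Doc. Math. {\bf 21} (2016), 1171--1192.

\bibitem{Lu} G.~Lusztig, {\em Characters of reductive groups over a finite
field}, Ann. of Math. Studies {\bf 107}, Princeton Univ. Press (1984).

\bibitem{MQYZ} J.-J.~Ma, C.~Qiu, Z.~Yun, J.~Zou, {\em Theta correspondence and
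Springer correspondence}, arXiv:2512.13020.

\bibitem{MS} J.~G.~M.~Mars, T.~A.~Springer, {\em Hecke algebra representations
related to spherical varieties}, Represent. Theory {\bf 2} (1998), 33--69.

\bibitem{MM} V.~Mazorchuk, V.~Miemietz, {\em Transitive $2$-representations of
finitary $2$-categories}, Trans. Amer. Math. Soc. {\bf 368} (2016), 7623--7644.

\bibitem{Mc1} W.~McGovern, {\em Cells of Harish-Chandra modules for real
classical groups}, Amer.~J. Math. {\bf 120} (1998), 211--228.

\bibitem{Mc2} W.~McGovern, {\em A triangularity result for associated varieties
of highest weight modules}, Comm. Algebra {\bf 28} (2000), 1835--1843.

\bibitem{Ro} W.~Rossmann, {\em Picard-Lefschetz theory for the coadjoint
quotient of a semisimple Lie algebra}, Invent. Math. {\bf 121} (1995), 531--578.

\bibitem{Sp} N.~Spaltenstein, {\em Classes unipotentes et sous-groupes de
Borel}, Lecture Notes in Math. {\bf 946} (1982).

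\bibitem{Ta} T.~Tanisaki, {\em Characteristic varieties of highest weight
modules and primitive quotients}, Adv. Stud. Pure Math. {\bf 14} (1988), 1--30.

\bibitem{Tp} P.~Trapa, {\em Leading-term cycles of Harish-Chandra modules and
partial orders on components of the Springer fiber}, Compos. Math. {\bf 143}
(2007), 515--540.

\bibitem{Tr} R.~Travkin, {\em Mirabolic Robinson-Schensted-Knuth
correspondence}, Selecta Math. (N.S.) {\bf 14} (2009), 727--758.

\bibitem{Wi} G.~Williamson, {\em A reducible characteristic variety in type
$A$}, Progr. Math. {\bf 312} (2015), 517--532.

\end{thebibliography}
\end{document}
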